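\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[The second moment of $3$-torsion]{The second moment of $3$-torsion in class groups of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_3(\Delta)$ be the size of the $3$-torsion subgroup of the class group of the quadratic field of discriminant $\Delta$. We prove that $\sum_{|\Delta|\leq X}h_3(\Delta)^2\ll X^{17/14+\eps}$. This improves the exponent $23/18$ of Heath-Brown and Pierce; it does not reach the exponent $1$ predicted by Cohen and Lenstra. We first count, using lattices of rank three, the ways in which a binary quadratic form can represent the cubes of three primes. From this count we deduce a bound for the contribution of the fields with large $3$-torsion, which has the predicted exponent $1$ on the range $h_3(\Delta)>X^{5/18}$. The estimate for the second moment follows, together with improved estimates for all moments of order greater than one. We end with an application to pairs of cubic fields with the same discriminant.
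\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}
The letter $\Delta$ always denotes the discriminant of a quadratic field. The letter $\eps$ denotes an arbitrarily small positive number, whose value may change from one line to the next. Implied constants depend at most on $\eps$, and in Corollary \ref{cor:moments} also on $k$ and $\kappa$. We write $\omega(n)$ for the number of distinct prime factors of $n$.

\subsection{Class groups}\label{sub:class}
Let $\Cl(\Delta)$ be the ideal class group of $\bbQ(\sqrt{\Delta})$, let $h(\Delta)$ be its order, and let $h_3(\Delta):=\#\Cl(\Delta)[3]$. The subgroup of cubes $\Cl(\Delta)^3$ has order $h(\Delta)/h_3(\Delta)$. The class number formula gives
\begin{equation}\label{eq:trivial}
h_3(\Delta)\leq h(\Delta)\ll |\Delta|^{1/2}\log|\Delta|\,,
\end{equation}
and the theorem of Davenport and Heilbronn \cite{DH} gives
\begin{equation}\label{eq:DH}
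\sum_{|\Delta|\leq X}h_3(\Delta)\ll X\,.
\end{equation}
For $\Delta>0$, let $\Delta^\ast<0$ be the discriminant of $\bbQ(\sqrt{-3\Delta})$. The map $\Delta\mapsto\Delta^\ast$ is injective and $|\Delta^\ast|\leq 3\Delta$. By Scholz's reflection theorem \cite{Scholz},
\begin{equation}\label{eq:Scholz}
h_3(\Delta)\leq h_3(\Delta^\ast)\,.
\end{equation}

\subsection{Lattices}\label{sub:lattices}
By a {\em lattice} we mean a discrete subgroup $\Lambda$ of the Euclidean space $\bbR^3$. Its covolume in the real vector space that it spans is denoted by $\det\Lambda$. If $\Lambda$ has rank three, its dual is $\Lambda^\vee:=\{y\in\bbR^3\,|\,y\cdot\Lambda\subseteq\bbZ\}$. We need two standard facts.

\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(i)] If a lattice $\Lambda$ of rank $r$ contains $r$ linearly independent vectors of length at most $\rho$, then $\det \Lambda\leq\rho^r$ and $\Lambda$ contains $O(\rho^r/\det\Lambda)$ vectors of length at most $\rho$.
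\item[(ii)] If $\Lambda$ has rank three and $y$ is a primitive vector of $\Lambda^\vee$, then $\Lambda\cap y^\perp$ is a lattice of rank two with $\det(\Lambda\cap y^\perp)=|y|\det\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), the bound on $\det\Lambda$ follows from Hadamard's inequality. Every point of the span of $\Lambda$ is within distance $r\rho/2$ of $\Lambda$. So the Voronoi cells of the vectors to be counted lie in a ball of radius $(1+r/2)\rho$, and it suffices to compare volumes. In (ii), the linear form $y$ maps $\Lambda$ onto $\bbZ$. Thus $\Lambda$ is a union of translates of $\Lambda\cap y^\perp$ lying in parallel planes which are spaced $1/|y|$ apart.
\end{proof}

\subsection{Split primes}\label{sub:split}
Given $Z\geq 2$, we call $\Delta$ {\em $Z$-good} if at least $Z/(8\log Z)$ of the primes in $(Z,2Z]$ split in $\bbQ(\sqrt\Delta)$. The next lemma is a standard use of the large sieve; Heath-Brown and Pierce \cite{HBP} remove an exceptional set in a similar way.

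\begin{lemma}\label{lem:good}
Let $X\geq 64$ and $X^{1/6}\leq Z\leq X$. All but $O(X^\eps)$ of the discriminants with $|\Delta|\leq 2X$ are $Z$-good.
\end{lemma}
\begin{proof}
We may take $X$ large. Then the number $P$ of primes in $(Z,2Z]$ is at least $Z/(2\log Z)$, and at most six of these primes divide a given $\Delta$. Let $\chi_\Delta$ be the quadratic character attached to $\Delta$. If $\Delta$ is not $Z$-good, then fewer than $P/4$ of these primes split, and so $|\sum_{Z<p\leq 2Z}\chi_\Delta(p)|\geq P/4$.

Heath-Brown's quadratic large sieve \cite[Cor.~2]{HB95} states that, for arbitrary complex numbers $a_n$,
$$
\sum_{\chi}\Big|\sum_{n\leq M}a_n\chi(n)\Big|^2\ll (QM)^\eps(Q+M)\sum_{\substack{n_1,n_2\leq M\\ n_1n_2\text{ a square}}}|a_{n_1}a_{n_2}|\,,
$$
where $\chi$ runs over the real primitive characters of conductor at most $Q$. We apply this to the sixth power of $\sum_{Z<p\leq 2Z}\chi(p)$, with $Q=2X$ and $M=(2Z)^6\geq Q$. The sum on the right is then the number of $12$-tuples of primes in $(Z,2Z]$ whose product is a square, which is $O(P^6)$. Hence the number of discriminants which are not $Z$-good is $\ll X^\eps Z^6P^6/P^{12}\ll X^\eps$.
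\end{proof}

\section{Triples of cubes}\label{sec:triples}
From now on, whenever $i,j,k$ occur together as indices, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. If an integral binary quadratic form takes the values $p_1^3,p_2^3,p_3^3$ at three vectors, then the linear relation between these vectors imposes three congruences on the $p_i$; see Proposition \ref{prop:forms} below. Here we count the solutions of these congruences.

\begin{definition}\label{def:N}
Given $Z\geq 2$ and $W\geq 1$, let $N(Z,W)$ be the number of pairs $(w,p)\in\bbZ^3\times\bbZ^3$ such that:
\begin{itemize}
\item[(a)] the integers $w_1,w_2,w_3$ are pairwise coprime and $0<|w_i|\leq W$;
\item[(b)] the integers $p_1,p_2,p_3$ are distinct primes in $(Z,2Z]$;
\item[(c)] we have $w_j^2p_j^3\equiv w_k^2p_k^3 \pmod{w_i}$ for $i=1,2,3$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:count}
We have $N(Z,W)\ll (ZW)^\eps\,(Z^3+Z^2W^{4/3}+W^3)$.
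\end{theorem}
\begin{proof}
We first replace the cubic congruences (c) by linear ones. Let $(w,p)$ satisfy (a)--(c). If $p_j$ divided $w_i$, then by (c) it would divide $w_k^2p_k^3$, hence $w_k$, contrary to (a). The same argument applies to $p_k$. Thus $w_jp_j$ and $w_kp_k$ are invertible modulo $w_i$, and there is a unique residue class $s_i$ modulo $w_i$ with $w_jp_j\equiv s_iw_kp_k$. Cubing this congruence and dividing by (c), we get
\begin{equation}\label{eq:roots}
w_j\equiv s_i^3w_k \pmod{w_i}\,,\qquad i=1,2,3\,.
\end{equation}
Consequently, $p$ belongs to the lattice
$$
\Lambda(w,s):=\{n\in\bbZ^3\,|\,w_jn_j\equiv s_iw_kn_k \ (\mathrm{mod}\ w_i)\text{ for }i=1,2,3\}\,.
$$
Put $D:=|w_1w_2w_3|$. It follows from (a) that $\det\Lambda(w,s)=D$. A unit modulo a prime power has at most three cube roots. So, for each $w$, the system \eqref{eq:roots} has at most $3^{\omega(D)}\ll W^\eps$ solutions $s=(s_1,s_2,s_3)$.

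Let $\nu(w,s)$ be the number of vectors $p\in\Lambda(w,s)$ satisfying (b). We have shown that $N(Z,W)\leq\sum\nu(w,s)$, where the sum runs over the pairs $(w,s)$ which satisfy (a) and \eqref{eq:roots}. We may restrict it to the pairs with $\nu(w,s)\geq 1$. The vectors satisfying (b) have length less than $4Z$. We divide the sum according to the dimension $r$ of the space spanned by all vectors of $\Lambda(w,s)$ of length at most $4Z$.

\smallskip

{\em The case $r=1$.} A vector satisfying (b) is primitive in $\bbZ^3$ and has positive coordinates, so a line through the origin contains at most one of them. Hence $\nu(w,s)=1$, and these pairs contribute $O(W^{3+\eps})$.

\smallskip

{\em The case $r=3$.} By Lemma \ref{lem:lattice}(i), $\nu(w,s)\ll Z^3/D$. These pairs contribute
$$
\ll Z^3W^\eps\sum_{w}\frac{1}{|w_1w_2w_3|}\ll Z^3W^\eps\,.
$$

\smallskip

{\em The case $r=2$.} Let $y$ be a primitive vector of $\Lambda(w,s)^\vee$ orthogonal to the plane spanned by the short vectors. By Lemma \ref{lem:dual} below, there is a non-zero vector $x\in\bbZ^3$ such that
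$$
a:=(w_1x_1,w_2x_2,w_3x_3)=w_1w_2w_3\,y
$$
and such that $F(x):=w_1x_1^3+w_2x_2^3+w_3x_3^3$ is divisible by $D$. By Lemma \ref{lem:lattice}(ii), the lattice $\Lambda(w,s)\cap y^\perp$ has determinant $|a|$. Lemma \ref{lem:lattice}(i) then yields
\begin{equation}\label{eq:plane}
\nu(w,s)\ll \frac{Z^2}{|a|}\qquad\text{and}\qquad |a|\leq 16Z^2\,.
\end{equation}

Suppose first that $F(x)\neq 0$. Then $|w_ix_i^3|\geq D/3$ for some $i$, and so
$$
|a|\geq |w_ix_i|\geq |w_i|^{2/3}(D/3)^{1/3}\gg |w_i|\,|w_jw_k|^{1/3}\,.
$$
By \eqref{eq:plane} and symmetry, the pairs of this kind contribute
$$
\ll Z^2W^\eps\sum_{w}\frac{1}{|w_1|\,|w_2w_3|^{1/3}}\ll Z^2W^{4/3+\eps}\,.
$$

Suppose next that $F(x)=0$. We claim that no coordinate of $x$ vanishes. Indeed, if $x_k=0$, then $w_ix_i^3=-w_jx_j^3\neq 0$. Any $p$ counted by $\nu(w,s)$ is orthogonal to $a$, so that $w_ix_ip_i=-w_jx_jp_j$. These two equations give $p_i/p_j=(x_i/x_j)^2$, which is impossible for distinct primes. This proves the claim.

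Let $z$ be the primitive vector of $\bbZ^3$ obtained by dividing $x$ by the greatest common divisor of its coordinates. Let $W_i,Y_i\in\{1,2,4,\ldots\}$ be determined by
\begin{equation}\label{eq:dyadic}
W_i\leq|w_i|<2W_i\,,\qquad Y_i\leq|z_i|<2Y_i\,,\qquad i=1,2,3\,.
\end{equation}
Since $W_i\leq W$ and $Y_i\leq 16Z^2$, there are $O((ZW)^\eps)$ possibilities for these six numbers. Fix one of them, and put $D_0:=W_1W_2W_3$ and $Y:=Y_1Y_2Y_3$. Comparing a maximum with a geometric mean, we have
\begin{equation}\label{eq:means}
|a|\geq\max_i W_iY_i\geq (D_0Y)^{1/3}\qquad\text{and}\qquad \max_i W_iY_i^3\geq D_0^{1/3}Y\,.
\end{equation}
We now bound the number of vectors $w$ that can occur, by the argument for ternary linear equations in \cite[Lem.~3]{HB84}. Fix $z$. The lattice $\Gamma:=\bigoplus_i W_i^{-1}\bbZ$ has determinant $1/D_0$, and $b:=(W_1z_1^3,W_2z_2^3,W_3z_3^3)$ is a primitive vector of $\Gamma^\vee$. Hence, by Lemma \ref{lem:lattice}(ii) and \eqref{eq:means},
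$$
\det(\Gamma\cap b^\perp)=|b|/D_0\geq Y/D_0^{2/3}\,.
$$
Since $F(z)=0$, the vector $(w_1/W_1,w_2/W_2,w_3/W_3)$ lies in $\Gamma\cap b^\perp$. It is primitive, by (a), and has length less than $4$. If all the vectors obtained in this way are proportional, then there are at most two of them. Otherwise, Lemma \ref{lem:lattice}(i) shows that there are $O(D_0^{2/3}/Y)$ of them. Summing over the $O(Y)$ choices of $z$, we find $O(Y+D_0^{2/3})$ vectors $w$. The number of vectors $w$ is also $O(D_0)$, by \eqref{eq:dyadic}. It is therefore
$$
\ll\min(D_0,Y)+D_0^{2/3}\ll D_0^{2/3}Y^{1/3}\,.
$$
Each $w$ occurs with $O(W^\eps)$ values of $s$. So, by \eqref{eq:plane} and \eqref{eq:means}, the pairs with $F(x)=0$ which satisfy \eqref{eq:dyadic} contribute
$$
\ll W^\eps\cdot D_0^{2/3}Y^{1/3}\cdot\frac{Z^2}{(D_0Y)^{1/3}}\ll Z^2W^{1+\eps}\,.
$$
The total contribution of the pairs with $F(x)=0$ is thus $O((ZW)^\eps Z^2W)$. Adding up the contributions of all the cases, we obtain the theorem.
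\end{proof}

\begin{lemma}\label{lem:dual}
Let $(w,s)$ satisfy condition \textup{(a)} and \eqref{eq:roots}, and let $y\in\Lambda(w,s)^\vee$. Then the numbers $x_i:=w_jw_ky_i$ are integers, and $w_1x_1^3+w_2x_2^3+w_3x_3^3$ is divisible by $w_1w_2w_3$.
\end{lemma}
\begin{proof}
Represent the classes $s_i$ by integers, let $e_1,e_2,e_3$ be the standard basis of $\bbZ^3$, and put $u_i:=(w_je_j-s_iw_ke_k)/w_i$. By definition, $\Lambda(w,s)$ is the dual of the lattice $\bbZ^3+\sum_i\bbZ u_i$. Hence $y=m+\sum_i t_iu_i$ with $m\in\bbZ^3$ and $t_i\in\bbZ$. Explicitly,
\begin{align*}
x_j&=w_iw_km_j+t_iw_jw_k-t_ks_kw_iw_j\,,\\
x_k&=w_iw_jm_k+t_jw_kw_i-t_is_iw_jw_k\,.
\end{align*}
These are integers, and $x_k\equiv -s_ix_j \pmod{w_i}$. Using \eqref{eq:roots}, we deduce that
$$
w_ix_i^3+w_jx_j^3+w_kx_k^3\equiv (w_j-s_i^3w_k)\,x_j^3\equiv 0\pmod{w_i}\,.
$$
This holds for $i=1,2,3$, and the three moduli are pairwise coprime.
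\end{proof}

\section{Fields with large $3$-torsion}\label{sec:tail}
Theorem \ref{thm:count} controls the part of the second moment which comes from large values of $h_3(\Delta)$.

\begin{theorem}\label{thm:tail}
For all $X\geq 1$ and $V\geq 1$, we have
\begin{equation}\label{eq:tail}
\sum_{\substack{|\Delta|\leq X\\ h_3(\Delta)>V}}h_3(\Delta)^2\ll X^\eps\Big(X+\frac{X^{11/6}}{V^3}+\frac{X^{5/2}}{V^6}\Big)\,.
\end{equation}
In particular, the left-hand side is $O(X^{1+\eps})$ when $V\geq X^{5/18}$.
\end{theorem}

Heath-Brown and Pierce \cite{HBP} proved that $\sum_{|\Delta|\leq X}h_3(\Delta)^4\ll X^{11/6+\eps}$, which bounds the left-hand side of \eqref{eq:tail} by $X^{11/6+\eps}/V^2$. Theorem \ref{thm:tail} is stronger for $X^{1/6}<V<X^{5/12}$. For larger $V$ and large $X$ the sum is empty, by \cite{EV}.

\begin{remark}[Related work]\label{rk:related}
The use of small split primes to bound torsion in class groups goes back to Soundararajan \cite{Sound} and to Ellenberg and Venkatesh \cite{EV}. Heath-Brown and Pierce \cite{HBP} take so many primes that, when $h_3(\Delta)$ is large, there must be {\em pairs} of prime ideals whose cubes lie in the same class, and they count these pairs on average over $\Delta$. We keep their framework but count {\em triples} of such prime ideals. The gain comes from the fact that a binary quadratic form is determined by its values at three pairwise independent vectors. The discriminant therefore drops out of the count, and only the congruences of Definition \ref{def:N} remain.
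\end{remark}

\subsection*{Proof of Theorem \ref{thm:tail}}
The right-hand side of \eqref{eq:tail} increases with $X$. By \eqref{eq:Scholz} and a dyadic subdivision, it is therefore enough to prove the same bound for the sum over the negative discriminants with $X<|\Delta|\leq 2X$, where $X$ is large. We may also assume that $V\leq X^{1/3}$, because the sum decreases with $V$ and the claimed bound is $O(X^{1+\eps})$ at $V=X^{1/3}$. Put
$$
Z:=\frac{X^{1/2}(\log X)^3}{V}\qquad\text{and}\qquad W:=\frac{16Z^3}{X^{1/2}}\,.
$$
Then $X^{1/6}\leq Z\leq X$ and $W\geq 1$. By Lemma \ref{lem:good} and \eqref{eq:trivial}, the discriminants which are not $Z$-good contribute $O(X^{1+\eps})$.

Let $T(\Delta)$ be the number of ordered triples $(p_1,p_2,p_3)$ of distinct primes in $(Z,2Z]$ which split in $\bbQ(\sqrt\Delta)$ and admit prime ideals $\fp_i\mid p_i$ with
\begin{equation}\label{eq:same}
[\fp_1]^3=[\fp_2]^3=[\fp_3]^3\quad\text{in }\Cl(\Delta)\,.
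\end{equation}
Suppose that $\Delta$ is $Z$-good and that $h_3(\Delta)>V$. Let $n$ be the number of split primes in $(Z,2Z]$, and let $C$ be the order of $\Cl(\Delta)^3$. Using \eqref{eq:trivial}, we have
$$
n\geq\frac{Z}{8\log X}\qquad\text{and}\qquad C\ll\frac{X^{1/2}\log X}{h_3(\Delta)}\leq\frac{Z}{(\log X)^2}\,.
$$
Hence $n\geq 4C$ for large $X$. Choose one prime ideal $\fp$ above each of the $n$ primes. For $c\in\Cl(\Delta)^3$, let $n_c$ be the number of chosen ideals with $[\fp]^3=c$. By H\"older's inequality,
$$
T(\Delta)\geq\sum_c n_c(n_c-1)(n_c-2)\geq\sum_c\max(n_c-2,0)^3\geq\frac{(n-2C)^3}{C^2}\geq\frac{n^3}{8C^2}\,.
$$
It follows that
\begin{equation}\label{eq:lower}
h_3(\Delta)^2\ll \frac{X(\log X)^5}{Z^3}\,T(\Delta)\,.
\end{equation}
We sum \eqref{eq:lower} over $\Delta$. By Proposition \ref{prop:forms} below and Theorem \ref{thm:count}, the $Z$-good discriminants with $h_3(\Delta)>V$ contribute
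\begin{align*}
\ll\frac{X^{1+\eps}}{Z^3}\,N(Z,W)&\ll X^{1+\eps}\Big(1+\frac{W^{4/3}}{Z}+\frac{W^3}{Z^3}\Big)\\
&\ll X^\eps\big(X+Z^3X^{1/3}+Z^6X^{-1/2}\big)\,.
\end{align*}
Substituting the value of $Z$, we obtain the right-hand side of \eqref{eq:tail}. \qed

\begin{proposition}\label{prop:forms}
With the above notation, $\sum_{-2X\leq\Delta<-X}T(\Delta)\leq N(Z,W)$.
\end{proposition}
\begin{proof}
Let $p=(p_1,p_2,p_3)$ be a triple counted by $T(\Delta)$. We will construct a vector $w$ such that $(w,p)$ is counted by $N(Z,W)$, and then recover $\Delta$ from $(w,p)$.

Take prime ideals as in \eqref{eq:same}, and an ideal $\fc$ in the class $[\fp_1]^{-3}$. Then $\fp_i^3\fc=(\alpha_i)$ for some elements $\alpha_i\in\fc$. After choosing a basis, we identify $\fc$ with $\bbZ^2$. The function $Q(\alpha):=\Nm(\alpha)/\Nm(\fc)$ is a positive definite integral quadratic form on $\fc$ of discriminant $\Delta$, and $Q(\alpha_i)=p_i^3$. The associated bilinear form $B(\alpha,\beta):=Q(\alpha+\beta)-Q(\alpha)-Q(\beta)$ is integral and satisfies
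\begin{equation}\label{eq:Gram}
4Q(\alpha)Q(\beta)-B(\alpha,\beta)^2=|\Delta|\det(\alpha,\beta)^2\,.
\end{equation}
Each $\alpha_i$ is a primitive vector of $\fc$. Indeed, if $\alpha_i\in m\fc$ for an integer $m>1$, then $m$ divides $\fp_i^3$, which is impossible because $p_i$ splits. As the $\alpha_i$ are primitive and the values $Q(\alpha_i)$ are distinct, no two of them are proportional.

The integers $v_i:=\det(\alpha_j,\alpha_k)$ are therefore non-zero. By \eqref{eq:Gram}, we have $|\Delta|v_i^2\leq 4(2Z)^6$, and so $|v_i|\leq W$. Let $g:=\gcd(v_1,v_2,v_3)$ and $w_i:=v_i/g$. By Cramer's rule,
\begin{equation}\label{eq:relation}
w_1\alpha_1+w_2\alpha_2+w_3\alpha_3=0\,.
\end{equation}
A prime dividing $w_i$ and $w_j$ would divide the vector $w_k\alpha_k$. Since $\alpha_k$ is primitive, it would also divide $w_k$, which contradicts the definition of $g$. Hence the $w_i$ are pairwise coprime. Moreover, \eqref{eq:relation} gives
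$$
w_j^2p_j^3=Q(w_k\alpha_k+w_i\alpha_i)=w_k^2p_k^3+w_iw_kB(\alpha_k,\alpha_i)+w_i^2p_i^3\equiv w_k^2p_k^3\pmod{w_i}\,.
$$
Thus $(w,p)$ satisfies conditions (a)--(c) of Definition \ref{def:N}.

Finally, put $A_i:=w_i^2p_i^3=Q(w_i\alpha_i)$. By \eqref{eq:relation}, $B(w_1\alpha_1,w_2\alpha_2)=A_3-A_1-A_2$. Applying \eqref{eq:Gram} to $w_1\alpha_1$ and $w_2\alpha_2$, we get
$$
(A_3-A_1-A_2)^2-4A_1A_2=\Delta\,(gw_1w_2w_3)^2\,.
$$
The left-hand side depends only on $(w,p)$. So $(w,p)$ determines the field $\bbQ(\sqrt\Delta)$, and with it $\Delta$. The map $(\Delta,p)\mapsto(w,p)$ is therefore injective.
\end{proof}

\section{Moments}\label{sec:moments}
We can now bound the full second moment.

\begin{theorem}\label{thm:main}
We have $\displaystyle\sum_{|\Delta|\leq X}h_3(\Delta)^2\ll X^{17/14+\eps}$.
\end{theorem}

The heuristics of Cohen and Lenstra \cite{CL} predict that $\sum_{|\Delta|\leq X}h_3(\Delta)^k$ is asymptotic to a constant multiple of $X$ for every integer $k\geq 1$; see \cite{Ellenberg} for a recent survey, and \cite{PTW} for the relation with the conjecture that $h_3(\Delta)\ll|\Delta|^\eps$. Davenport and Heilbronn \cite{DH} proved the case $k=1$. For $k=2$, the best earlier bound known to us is the bound $X^{23/18+\eps}$ of Heath-Brown and Pierce \cite{HBP}. Theorem \ref{thm:main} lowers the exponent from $1.277\ldots$ to $1.214\ldots$. The conjectured exponent $1$ remains open.

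Call a real number $\kappa$ {\em admissible} if $h_3(\Delta)\ll|\Delta|^{\kappa+\eps}$. Ellenberg and Venkatesh \cite{EV} showed that $1/3$ is admissible, and Chan and Koymans \cite{CK} showed that $0.32$ is admissible. To deduce Theorem \ref{thm:main} from \eqref{eq:DH} and a pointwise bound alone, one would need $\kappa=3/14$.

\begin{corollary}\label{cor:moments}
Let $\kappa\geq 5/18$ be admissible. For every real number $k\geq 1$,
$$
\sum_{|\Delta|\leq X}h_3(\Delta)^k\ll X^{(3k+11)/14+\eps}+X^{1+(k-2)\kappa+\eps}\,.
$$
In particular, this sum is $O(X^{(3k+11)/14+\eps})$ for $1\leq k\leq 19/5$, and $O(X^{(k+1)/3+\eps})$ for $k\geq 19/5$.
\end{corollary}

The exponents obtained in \cite{HBP} are $(5k+13)/18$ for $1\leq k\leq 4$ and $(2k+3)/6$ for $k\geq 4$. Those of Corollary \ref{cor:moments} are smaller for every $k>1$. For example, the exponent of the third moment drops from $14/9$ to $10/7$. With $\kappa=0.32$, that of the fourth moment drops from $11/6$ to $23/14$.

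\subsection*{Proof of Theorem \ref{thm:main}}
Put $V_0:=X^{3/14}$. By \eqref{eq:DH}, the discriminants with $h_3(\Delta)\leq V_0$ contribute $O(V_0X)=O(X^{17/14})$. By Theorem \ref{thm:tail}, the remaining ones contribute $\ll X^\eps(X+X^{25/21}+X^{17/14})\ll X^{17/14+\eps}$. \qed

\subsection*{Proof of Corollary \ref{cor:moments}}
Let $V_0$ be as above. By \eqref{eq:DH}, the discriminants with $h_3(\Delta)\leq V_0$ contribute $O(V_0^{k-1}X)=O(X^{(3k+11)/14})$. Divide the others into $O(\log X)$ ranges $V<h_3(\Delta)\leq 2V$, with $V_0\leq V\ll X^{\kappa+\eps}$. By Theorem \ref{thm:tail}, each range contributes
$$
\ll X^\eps\,V^{k-2}\Big(X+\frac{X^{11/6}}{V^3}+\frac{X^{5/2}}{V^6}\Big)\,.
$$
After multiplying out, each of the three terms is monotone in $V$, so it is enough to consider the two endpoints. At $V=V_0$ the expression is $O(X^{(3k+11)/14+\eps})$. At $V\asymp X^{\kappa+\eps}$ the bracket is $O(X)$, because $\kappa\geq 5/18$, and the expression is $O(X^{1+(k-2)\kappa+\eps})$. For the last assertion, take $\kappa=1/3$. \qed

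\begin{remark}[Limit of the method]
The exponent $17/14$ is determined by the term $W^3$ in Theorem \ref{thm:count}. At $V=V_0$ we have $Z=X^{2/7+o(1)}$ and $W=X^{5/14+o(1)}$. One expects most of the lattices $\Lambda(w,s)$ to have no non-zero vector of length $O(Z)$ in this range, whereas our proof allows a solution in each of them. Any power saving in the term $W^3$ near this range would lower the exponent in Theorem \ref{thm:main}.
\end{remark}

\section{Cubic fields with the same discriminant}\label{sec:cubic}
Given an integer $d$, let $m(d)$ be the number of isomorphism classes of cubic fields of discriminant $d$. Thus $\sum_{|d|\leq X}m(d)^2$ counts the ordered pairs of cubic fields which have the same discriminant, of absolute value at most $X$.

\begin{theorem}\label{thm:cubic}
We have $\displaystyle\sum_{|d|\leq X}m(d)^2\ll X^{17/14+\eps}$.
\end{theorem}

By \cite{DH}, the pairs consisting of two isomorphic fields already contribute $\gg X$ to this sum.

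\begin{proof}
A cyclic cubic field of conductor $f$ has discriminant $f^2$, and there are at most $3^{\omega(f)}$ such fields. So the square values of $d$ contribute $O(X^{1/2+\eps})$.

Any other discriminant of a cubic field can be written uniquely as $d=\Delta f^2$ with $f\geq 1$. By a theorem of Hasse \cite{Hasse}, the Galois closure of such a field is a cyclic cubic extension of $\bbQ(\sqrt\Delta)$ of conductor $f$. Hence $m(d)$ is at most the size of the $3$-torsion subgroup of the ray class group of $\bbQ(\sqrt\Delta)$ modulo $f$. This group is an extension of $\Cl(\Delta)$ by a quotient of $(\cO/f\cO)^\times$, where $\cO$ is the ring of integers of $\bbQ(\sqrt\Delta)$. The $3$-rank of $(\cO/f\cO)^\times$ is at most $2\omega(f)+O(1)$, and so $m(\Delta f^2)\ll f^\eps h_3(\Delta)$. By Theorem \ref{thm:main}, these values of $d$ contribute
\[
\ll X^\eps\sum_{f\leq X^{1/2}}\ \sum_{|\Delta|\leq X/f^2}h_3(\Delta)^2\ll X^\eps\sum_{f\geq 1}\Big(\frac{X}{f^2}\Big)^{17/14}\ll X^{17/14+\eps}\,.\qedhere
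\]
\end{proof}

\end{document}
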